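# The Higher-Order Smoothings of Sublinear Functions and Convex Bodies in Nonseparable Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation of norms, sublinear functions and convex bodies by ones with many derivatives, in Banach spaces of arbitrary density. We prove that every equivalent norm on every Hilbert space is a limit of $C^\infty$ norms, uniformly on bounded sets. For nonseparable Hilbert spaces, this problem was open even for $C^2$ norms. More generally, the existence of one equivalent $C^k$ norm implies that such norms are dense in each of the following: spaces with an unconditional basis of any cardinality, and closed subspaces of $L_p(\mu)$ or of a Schatten class, $1<p<\infty$. We apply these results to general convex functions and to functions with a Lipschitz gradient.

## 1 Introduction

Replacing a convex function by a nearby smooth convex function is a basic operation in analysis and optimization. In finite dimensions, mollification supplies as many derivatives as desired. In infinite dimensions, the general tools either stop at one derivative or give up convexity:

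- The envelopes of Moreau [17] and Lasry and Lions [15] give approximations with a Lipschitz gradient on any Hilbert space. In Euclidean spaces, Samakhoana and Grimmer [19] identified all the best such approximations of sublinear functions and convex cones.
- Toruńczyk's partitions of unity [21] give $C^\infty$ approximations of continuous functions on any Hilbert space. They do not preserve convexity.
- Nemirovski and Semenov [18] showed that Lipschitz functions on the Hilbert ball cannot in general be approximated by functions with a uniformly continuous second derivative.

Approximations that are both convex and highly differentiable have required special constructions:

- Deville, Fonf and Hájek [6] obtained them in many separable spaces, including $\ell_2$. Hájek and Talponen [13] completed the separable theory: if a separable space has an equivalent $C^k$ norm, then every equivalent norm is a limit of $C^k$ norms.
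- Among nonseparable spaces, Bible and Smith [3] proved density of the $C^\infty$ norms on $c_0(\Gamma)$. Smith and Troyanski [20] extended this to certain Lorentz preduals and certain Orlicz, Nakano and $C(K)$ spaces. These spaces are isomorphically polyhedral, so the method reaches no infinite-dimensional reflexive space.
- Dantas, Hájek and Russo [5] constructed smooth approximations on suitable dense subspaces, which need not be complete.

Whether the separable theorem survives without separability is a long-standing question in renorming theory; see [7, 10, 11] for background. To the best of our knowledge, it has remained open for every nonseparable Hilbert space and every $k\ge2$.

**Our Contributions.** We address the following question:

$$\textbf{Can every equivalent norm on a Hilbert space be approximated by smooth norms?}$$

*The answer is yes, with $C^\infty$ norms, in every Hilbert space.* We prove this for a larger class of spaces, which we call truncatable, and for their closed subspaces. In any such space, one equivalent $C^k$ norm suffices to smooth every continuous sublinear function and every convex body to order $k$. The result contains the theorem of [13] and the $C^\infty$ theorem for $c_0(\Gamma)$ in [3]. It also covers all $\ell_p(\Gamma)$, $L_p(\mu)$ and Schatten classes with $1<p<\infty$.

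Our construction shares some structure with the optimal smoothings in [19]. These are infimal convolutions with a quadratic. Their error is governed by a width, whose formula can be rewritten as
$$\min_x\max_{q\in\partial\sigma(0)}\tfrac12\|x+q\|^2 .$$
So the quality of a smoothing of $\sigma$ is decided by how well one translated ball covers $\partial\sigma(0)$, and its regularity comes from an infimal convolution. We also smooth by infimal convolution, but cover $\partial\sigma(0)$ by many translates of small sets. Each small set is the intersection of a ball with a box. The main step is to dominate its support function by an infimal convolution that inherits all $k$ derivatives of the given norm.

Two further ingredients have precedents. Combining finite-dimensional pieces with a small smooth term for the remainder goes back to [6, 13]. Favoring functionals of small support, so that a supremum becomes locally finite, comes from [9, 3]. The new ingredients are the ball-and-box remainders and their smoothing, which replace the enumeration of coordinates used in the separable case.

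**Outline.** Section 2 fixes notation. Section 3 defines smoothable and truncatable spaces. Section 4 states the main theorems, applies them to classical spaces, and then proves them. Section 5 treats general convex functions and functions with a Lipschitz gradient.

## 2 Preliminaries

All Banach spaces are real, and $B_X$ denotes the closed unit ball of $X$. Throughout, $k\in\{1,2,\dots,\infty\}$.

**Smooth Functions and Bodies.** A function is $C^k$ if it is $k$ times continuously Fréchet differentiable. A norm or sublinear function is called $C^k$ if it is $C^k$ away from the origin. A *convex body* is a bounded closed convex set with nonempty interior. It is $C^k$ if its gauge with respect to some interior point is $C^k$.

We use two standard facts about a continuous convex function. If it is Fréchet differentiable everywhere, then it is $C^1$. If it has a norm-continuous selection of subgradients on an open set, then that selection is its Fréchet derivative there.

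**Kernels.** Suppose $X$ has a $C^k$ norm $N$ with $\|\cdot\|\le N\le M\|\cdot\|$. For $\kappa>0$, let $\chi_\kappa$ be the convolution of $t\mapsto\max\{t,\kappa\}$ with an even $C^\infty$ probability density supported in $[-\kappa/2,\kappa/2]$. Put $\omega_\kappa=\chi_\kappa\circ N$. This function is constant near the origin, so it is $C^k$ on all of $X$. It is convex and $M$-Lipschitz, and
$$\max\{\|x\|,\kappa\}\le\omega_\kappa(x)\le M\|x\|+2\kappa. \tag{2.1}$$

**Bases.** An *M-basis* of $Y$ is a biorthogonal system $(e_\gamma,e_\gamma^*)_{\gamma\in\Gamma}$ in which the $e_\gamma$ span a dense subspace and the $e_\gamma^*$ separate points. It is *shrinking* if the $e_\gamma^*$ span a norm-dense subspace of $Y^*$. We always assume $\|e_\gamma\|\le1$. For $q\in Y^*$, write
$$\operatorname{supp}q=\{\gamma: q(e_\gamma)\ne0\},\qquad |q|_\infty=\sup_\gamma|q(e_\gamma)|.$$
If the basis is shrinking, then $(q(e_\gamma))_\gamma\in c_0(\Gamma)$ for every $q\in Y^*$. We use the following known result [12, Chapter 6]: *every closed subspace of a space with a shrinking M-basis has a shrinking M-basis.*

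**Maxima of Affine Functions.** Let $X$ be a closed subspace of $Y$. For a nonempty weak\*-compact set $K\subseteq Y^*\times\mathbb R$, define
$$f_K(x)=\max_{(q,c)\in K}\big(q(x)-c\big),\qquad x\in X.$$
By the Hahn–Banach theorem, an $L$-Lipschitz sublinear function $\sigma$ on $X$ equals $f_K$ for $K=\{(q,0):\|q\|\le L,\ q|_X\le\sigma\}$.

## 3 Smoothable and Truncatable Spaces

The first definition is the property we want to establish.

**Definition 3.1.** A Banach space $X$ is *$C^k$-smoothable* if, for every continuous sublinear $\sigma:X\to\mathbb R$ and every $\varepsilon>0$, there is a $C^k$ sublinear function $\tau$ with
$$\sigma\le\tau\le\sigma+\varepsilon\|\cdot\|.$$

If $\sigma$ is an equivalent norm, then $x\mapsto(\tau(x)+\tau(-x))/2$ is an equivalent $C^k$ norm satisfying the same inequalities. So the $C^k$ norms are dense in a $C^k$-smoothable space.

The second definition is our hypothesis. It does not involve smoothness.

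**Definition 3.2.** A Banach space $Y$ is *truncatable* if it has an M-basis and weak\*-compact sets $\Sigma_1,\Sigma_2,\ldots\subseteq\operatorname{span}\{e_\gamma^*\}$ with the following property. For every $q\in B_{Y^*}$ there are $v_n\in\Sigma_n$ such that
$$\|q-v_n\|\to0\qquad\text{and}\qquad |q-v_n|_\infty\le 1/n\ \text{ for every }n. \tag{3.1}$$

Such a basis is automatically shrinking. The norm convergence in (3.1) may be arbitrarily slow, depending on $q$. Only the coordinatewise error must be uniform.

A convenient choice is
$$\Sigma_n=\{v\in B_{Y^*}:|\operatorname{supp}v|\le m_n\} \tag{3.2}$$
for some integers $m_n$. This set is weak\*-compact, since having more than $m_n$ nonzero coordinates is a weak\*-open condition.

### 3.1 Example: Truncating in a Hilbert Space

Let $Y=\ell_2(\Gamma)$ and $\|q\|\le1$. Let $v_n$ keep the coordinates of $q$ that exceed $1/n$ in absolute value. There are at most $n^2$ of them, and (3.1) holds. So every Hilbert space is truncatable, with $m_n=n^2$.

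This example shows why boxes are needed. Suppose we only record that the remainder $u=q-v_n$ has norm at most $\varepsilon$ and vanishes on a finite set $F$. Then the best bound on $u(x)$ is $\varepsilon\|x|_{\Gamma\setminus F}\|$. When $\Gamma=\mathbb N$, one can take $F=\{1,\dots,n\}$, and this bound tends to zero. When $\Gamma$ is uncountable, no sequence of finite sets works for all $x$. If we also record that $|u|_\infty\le1/n$, the bound on $u(x)$ tends to zero for every fixed $x$, wherever the large coordinates of $q$ lie.

## 4 Smoothings of Sublinear Functions and Convex Bodies

Let $X$ be a closed subspace of a truncatable space $Y$. Fix a nonempty weak\*-compact set $K\subseteq B_{Y^*}\times\mathbb R$ and $\varepsilon\in(0,1)$. Our construction uses three objects, the *tails*, *centers* and *width* of level $n$:
$$
\begin{aligned}
U_n&=\{u\in Y^*:\|u\|\le\varepsilon,\ |u|_\infty\le1/n\},\\
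K_n&=\{(v,c): v\in\Sigma_n,\ (v+u,c)\in K\text{ for some }u\in U_n\},\\
r_n(x)&=\max_{u\in U_n}u(x).
\end{aligned}
$$

**Lemma 4.1.** *The following hold.*

1. *Each $K_n$ is weak\*-compact.*
2. *Every $(q,c)\in K$ equals $(v+u,c)$ for some $n$, some $(v,c)\in K_n$ and some $u\in U_n$.*
3. *If $(v,c)\in K_n$, then $v(x)-c\le f_K(x)+r_n(x)$ for all $x\in X$.*
4. *$r_n(x)\to0$ for every $x\in X$.*

*Proof.* The set $U_n$ is symmetric and weak\*-compact. Hence $K_n=(\Sigma_n\times\mathbb R)\cap(K+U_n\times\{0\})$, which gives the first and third claims. The second follows from (3.1) by taking $n$ with $\|q-v_n\|\le\varepsilon$. For the last, any finite combination $y=\sum a_\gamma e_\gamma$ gives
$$0\le r_n(x)\le\varepsilon\|x-y\|+\frac1n\sum|a_\gamma|,$$
and such $y$ are dense in $Y$. ∎

### 4.1 Existence of Smoothings of Every Available Order

Proofs of the next three theorems are given in Section 4.3.

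**Theorem 4.2.** *Let $X$ be a closed subspace of a truncatable space $Y$, and suppose $X$ has an equivalent $C^k$ norm. For every nonempty weak\*-compact $K\subseteq Y^*\times\mathbb R$ and every $\eta>0$, there is a convex $C^k$ function $g:X\to\mathbb R$ with*
$$f_K\le g\le f_K+\eta(1+\|\cdot\|).$$

**Theorem 4.3.** *A closed subspace of a truncatable space is $C^k$-smoothable if and only if it has an equivalent $C^k$ norm. In particular, every Hilbert space is $C^\infty$-smoothable.*

**Theorem 4.4.** *Let $X$ be as in Theorem 4.2, let $C\subseteq X$ be a convex body, and let $\varepsilon>0$. There are $C^k$ convex bodies $S^{\rm in}\subseteq C\subseteq S^{\rm out}$ at Hausdorff distance at most $\varepsilon$ from each other.*

**4.1.1 Two Remarks on the Theorems.** First, the error in Theorem 4.2 cannot in general be made bounded on all of $X$. Take $X=L_4[0,1]$, which has a $C^\infty$ norm and is covered by Section 4.2. Since $\ell_{3/2}$ embeds in $L_{4/3}$, there is a bounded linear surjection $Q:X\to\ell_3$.

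Suppose a convex $C^3$ function $g$ stayed within bounded distance of $x\mapsto\|Qx\|$. It would be bounded, hence constant, on each coset of $\ker Q$. By the open mapping theorem, it would induce a convex $C^3$ function on $\ell_3$ within bounded distance of the norm. After symmetrizing, the gauge of a sublevel set would be an equivalent $C^3$ norm on $\ell_3$. No such norm exists [7, Chapter V].

Second, the ambient space $Y$ need not be smooth. We do not know whether every reflexive space embeds in a truncatable one, and we do not settle the approximation problem for arbitrary Banach spaces.

### 4.2 Some Families of Truncatable Spaces

Below, $p'$ denotes the exponent conjugate to $p\in(1,\infty)$.

**4.2.1 Spaces with an Unconditional Basis.** Let $Y$ have a normalized unconditional basis $(e_\gamma)_{\gamma\in\Gamma}$ and an equivalent $C^1$ norm. Then $Y$ contains no copy of $\ell_1$, so the basis is shrinking by James's theorem [8]. Let $D$ bound the norms of the coordinate projections, and put
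$$\Sigma_n=\{v\in DB_{Y^*}:\text{ for each }\gamma,\ v(e_\gamma)=0\text{ or }|v(e_\gamma)|\ge1/n\}.$$
This set is weak\*-compact. Its elements are finitely supported because their coordinates lie in $c_0(\Gamma)$. Given $q\in B_{Y^*}$, let $v_n$ keep the coordinates exceeding $1/n$ in absolute value. Since $(e_\gamma^*)$ is an unconditional basis of $Y^*$, (3.1) holds.

**4.2.2 Lebesgue Spaces.** By Maharam's theorem [14], every $L_p(\mu)$ embeds isometrically in
$$Y=\ell_p\big(J;L_p(\{-1,1\}^I)\big)$$
for suitable sets $I$ and $J$. For $j\in J$ and a finite set $S\subseteq I$, let $e_{j,S}$ be $2^{-|S|}$ times the Walsh function indexed by $S$ in the $j$th summand. These vectors form an M-basis.

Let $q=(q_j)\in B_{Y^*}$ and $t=\max\{p,p'\}$. Bessel's inequality (if $p'\ge2$) or the Hausdorff–Young inequality (if $p'<2$) gives
$$\sum_{j,S}|\widehat{q_j}(S)|^t\le1.$$
So at most $n^t$ pairs satisfy $|q(e_{j,S})|>1/n$, and each has $2^{|S|}<n$. Let $J_n$ collect the indices $j$ in these pairs, and let $I_n$ be the union of their sets $S$. Define $v_n$ by replacing $q_j$ with its conditional expectation given the variables in $I_n$ when $j\in J_n$, and with zero otherwise.

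Then $\|v_n\|\le1$ and $|q-v_n|_\infty\le1/n$. The support of $v_n$ has at most $|J_n|2^{|I_n|}$ elements, which is bounded in terms of $n$ and $t$. As $n$ grows, $J_n$ and $I_n$ increase to contain every index and variable occurring in a nonzero coefficient of $q$. Martingale convergence and dominated convergence give $\|q-v_n\|\to0$. Hence $Y$ is truncatable with the choice (3.2).

**4.2.3 Schatten Classes.** Let $Y=S_p(\ell_2(I))$, with the matrix units as M-basis. The entries of $q\in B_{S_{p'}}$ satisfy $\sum_{a,b}|q_{ab}|^t\le1$ for $t=\max\{2,p'\}$. Let $I_n$ contain the row and column indices of all entries exceeding $1/n$ in absolute value, so that $|I_n|\le2n^t$. Let $v_n$ be the compression of $q$ to $I_n\times I_n$. These compressions have norm at most one and converge to $q$ in $S_{p'}$. So (3.1) holds with the choice (3.2).

**4.2.4 Separable Spaces.** A separable space with a $C^1$ norm has a separable dual. By Zippin's theorem [22], it embeds in a space $Y$ with a shrinking Schauder basis. Scale that basis so that $\|e_j\|\le1/j$, and let $P_n$ be its partial sum projections. Then $\Sigma_n=P_n^*B_{Y^*}$ and $v_n=P_n^*q$ satisfy (3.1).

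The norm of $L_p(\mu)$ is $C^k$ for every integer $k<p$, and it is $C^\infty$ for even $p$ [4, 7]. For even $p$, the $p$th power of the Schatten norm is a polynomial. Theorem 4.3 therefore gives the following.

| Space (of any density) | Equivalent norms are approximable by |
|---|---|
| Hilbert space | $C^\infty$ norms |
| Closed subspace of $L_p(\mu)$ or $S_p$, $p$ even | $C^\infty$ norms |
| Closed subspace of $L_p(\mu)$, $1<p<\infty$ | $C^k$ norms, for each $k<p$ |
| Closed subspace of $L_p(\mu)$ or $S_p$, $1<p<\infty$, having a $C^k$ norm | $C^k$ norms |
| Space with an unconditional basis and a $C^k$ norm | $C^k$ norms |

### 4.3 Proofs of the Main Theorems

We first smooth the widths $r_n$ (Lemma 4.5). We then record how to smooth a locally finite supremum (Lemma 4.6). Theorem 4.2 combines the two, and Theorems 4.3 and 4.4 follow by taking gauges.

Throughout, $X$ has a $C^k$ norm with constant $M\ge1$ as in Section 2.

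**Lemma 4.5.** *There are convex, $\varepsilon M$-Lipschitz, $C^k$ functions $\rho_n:X\to\mathbb R$ such that, for every $x\in X$,*
$$r_n(x)\le\rho_n(x)\le\varepsilon(M\|x\|+2)\qquad\text{and}\qquad\rho_n(x)\to0.$$

*Proof.* The space $X$ has a shrinking M-basis. So there is a family $(x_\lambda)_{\lambda\in\Lambda}\subseteq B_X$ with dense span such that $(x^*(x_\lambda))_\lambda\in c_0(\Lambda)$ for every $x^*\in X^*$. The operator
$$T:\ell_1(\Lambda)\to X,\qquad Ta=\sum_\lambda a_\lambda x_\lambda,$$
is therefore weak\*-to-weak continuous.

Fix an even convex $C^\infty$ function $\Psi:\mathbb R\to\mathbb R$ that vanishes on $[-1,1]$ and grows superlinearly. Its Fenchel conjugate $\Psi^*$ is finite and continuous, with $\Psi^*(0)=0$ and $\Psi^*(b)\ge|b|$.

For a given $n$, set $\omega=\varepsilon\omega_{1/n}$ and $s_\lambda=r_n(x_\lambda)+1/n$. Define the infimal convolution
$$\rho_n(x)=\inf_{a\in\ell_1(\Lambda)}\mathcal J(x,a),\qquad \mathcal J(x,a)=\omega(x-Ta)+\sum_\lambda\Psi^*(s_\lambda a_\lambda).$$
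Since $\mathcal J$ is nonnegative, jointly convex and $\varepsilon M$-Lipschitz in $x$, the function $\rho_n$ is convex and $\varepsilon M$-Lipschitz.

*Bounds.* For $u\in U_n$, we have $u(x-Ta)\le\omega(x-Ta)$ by (2.1). Also
$$u(Ta)\le\sum_\lambda s_\lambda|a_\lambda|\le\sum_\lambda\Psi^*(s_\lambda a_\lambda).$$
Adding these gives $r_n\le\rho_n$. Taking $a=0$ gives the stated upper bound.

Now fix a finitely supported $a$. By Lemma 4.1, each $s_\lambda$ tends to zero as $n\to\infty$. Hence
$$\limsup_n\rho_n(x)\le\varepsilon M\|x-Ta\|.$$
The right side can be made arbitrarily small, so $\rho_n(x)\to0$.

*Optimality conditions.* Fix $n$. The function $\mathcal J(x,\cdot)$ is weak\* lower semicontinuous and is at least $\|a\|_1/n$. So the infimum is attained. Write $z^*=\omega'(x-Ta)$. At a minimizer, varying one coordinate gives $z^*(x_\lambda)\in s_\lambda\,\partial\Psi^*(s_\lambda a_\lambda)$. Equivalently,
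$$a_\lambda=\frac1{s_\lambda}\Psi'\!\left(\frac{z^*(x_\lambda)}{s_\lambda}\right)\qquad\text{for all }\lambda\in\Lambda. \tag{4.1}$$
Conversely, suppose $(x,a)$ satisfies (4.1). Adding the subgradient inequalities for $\omega$ and for each coordinate gives
$$\mathcal J(x',a')\ge\mathcal J(x,a)+z^*(x'-x)\qquad\text{for all }x',a'.$$
Thus $a$ is a minimizer and $z^*\in\partial\rho_n(x)$.

*Smoothness.* Fix $x_0$, a minimizer $a^0$, and $z_0^*=\omega'(x_0-Ta^0)$. The convex function $\rho_n$ lies below the $C^1$ function $\mathcal J(\cdot,a^0)$ and touches it at $x_0$. So $\rho_n$ is Fréchet differentiable at $x_0$. This settles the case $k=1$.

Let $k\ge2$. The set
$$F=\{\lambda:|z_0^*(x_\lambda)|\ge1/(2n)\}$$
is finite. Since $s_\lambda\ge1/n$ and $\Psi'$ vanishes on $[-1,1]$, (4.1) shows that $a^0$ is supported in $F$.

Consider the equations (4.1) for $\lambda\in F$ only, with unknown $a\in\mathbb R^F$ and parameter $x$. They form a $C^{k-1}$ system. Its Jacobian in $a$ at $(x_0,a^0)$ is $I+DH$, where
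$$D=\operatorname{diag}\Big(s_\lambda^{-2}\,\Psi''\big(z_0^*(x_\lambda)/s_\lambda\big)\Big)_{\lambda\in F},\qquad H=\big(\omega''(x_0-Ta^0)[x_\lambda,x_\nu]\big)_{\lambda,\nu\in F}.$$
Both matrices are positive semidefinite. If $(I+DH)b=0$, then $\langle Hb,b\rangle+\langle DHb,Hb\rangle=0$. This forces $Hb=0$, and then $b=0$. So the Jacobian is invertible.

The implicit function theorem gives a $C^{k-1}$ solution $a(x)\in\mathbb R^F$ near $x_0$ with $a(x_0)=a^0$. Put $z^*(x)=\omega'(x-Ta(x))$. For $x$ close to $x_0$, we have $\|z^*(x)-z_0^*\|<1/(2n)$. Therefore
$$|z^*(x)(x_\lambda)|<1/n\le s_\lambda\qquad\text{for every }\lambda\notin F.$$
So the equations (4.1) outside $F$ also hold, with $a_\lambda=0$. It follows that $z^*(x)$ is a $C^{k-1}$ selection of subgradients of $\rho_n$ near $x_0$. Hence $\rho_n$ is $C^k$ there. ∎

The next lemma is a version of the usual Orlicz-type gluing argument.

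**Lemma 4.6.** *Let $\Omega\subseteq X$ be open and convex, let $(h_i)$ be a family of convex $C^k$ functions on $\Omega$, and let $0<\delta_i\le\delta$. Suppose $h=\sup_ih_i$ is finite. Suppose also that each $x_0\in\Omega$ has a neighborhood $O$ and a number $c_0<h(x_0)$ such that*
$$h_i+\delta_i\le c_0\ \text{ on }O\qquad\text{for all but finitely many }i. \tag{4.2}$$
*Then there is a convex $C^k$ function $g$ on $\Omega$ with $h\le g\le h+\delta$.*

*Proof.* Choose a convex $C^\infty$ function $\varphi$ with $\varphi=0$ on $(-\infty,-1]$, $\varphi'>0$ on $(-1,\infty)$, and $\varphi(0)=1$. Define
$$\Theta(x,t)=\sum_i\varphi\!\left(\frac{h_i(x)-t}{\delta_i}\right)\in[0,\infty],\qquad g(x)=\inf\{t:\Theta(x,t)\le1\}.$$
The function $\Theta$ is jointly convex and nonincreasing in $t$, so $g$ is convex. If $\Theta(x,t)\le1$, then $h_i(x)\le t$ for every $i$. Also $\Theta(x,h(x)+\delta)=0$. Thus $h\le g\le h+\delta$.

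By (4.2), only finitely many terms of $\Theta$ are nonzero on $O\times(c_0,\infty)$, so $\Theta$ is $C^k$ there. This open set contains $(x_0,g(x_0))$, and continuity gives $\Theta(x_0,g(x_0))=1$. Some term is therefore positive, so $\partial_t\Theta<0$ at this point. The implicit function theorem gives a $C^k$ solution $t(x)$ of $\Theta(x,t)=1$ near $x_0$, along which $\partial_t\Theta<0$. By monotonicity in $t$, this solution is $g$. ∎

**4.3.1 Proof of Theorem 4.2.** After scaling, we may assume $K\subseteq B_{Y^*}\times\mathbb R$. Fix $\varepsilon\in(0,1)$, write $f=f_K$, and let $\rho_n$ be given by Lemma 4.5. Put
$$w=2\omega_1,\qquad b_{n,m}=\varepsilon\,2^{-n}4^{-m}.$$
By (2.1), $1+\|x\|\le w(x)\le2M\|x\|+4$.

*The pieces.* For each $n$ and each finite set $F\subseteq\Gamma$, consider
$$\{(v,c)\in K_n:\operatorname{supp}v=F\}.$$
This is a bounded subset of a finite-dimensional space. Choose a finite subset $A_{n,F}$ that is $(b_{n,|F|}/4)$-dense in it for the norm $\|v\|+|c|$.

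Our indices are the triples $i=(n,v,c)$ with $(v,c)\in A_{n,F}$ for some $F$. We call $n$ the level of $i$, and define
$$\delta_i=b_{n,|\operatorname{supp}v|},\qquad h_i(x)=v(x)-c+\rho_n(x)+\delta_iw(x),\qquad h=\sup_ih_i .$$
The functions $h_i$ are convex and $C^k$, and they share a Lipschitz constant.

*Three inequalities.* By Lemma 4.1(3) and $r_n\le\rho_n$, every index of level $n$ satisfies
$$h_i+\delta_i\le f+2\rho_n+2^{1-n}\varepsilon w. \tag{4.3}$$
In particular, $h$ is finite. Next, every $(v,c)\in K_n$ is close to an element of $A_{n,\operatorname{supp}v}$, so
$$h(x)\ge v(x)-c+\rho_n(x)+\tfrac34b_{n,|\operatorname{supp}v|}\,w(x). \tag{4.4}$$
Finally, fix $x$ and choose $(q,c)\in K$ attaining $f(x)$. Write $q=v+u$ as in Lemma 4.1(2). Since $u(x)\le\rho_n(x)$, (4.4) gives the strict inequality
$$h(x)>f(x). \tag{4.5}$$

*Local finiteness.* Fix $x$. We claim there is $c_0<h(x)$ such that $h_i(x)+\delta_i\le c_0$ for all but finitely many $i$. Because of the common Lipschitz constant, the claim implies (4.2), with a slightly larger $c_0$.

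If the claim fails, there are distinct indices $i_j=(n_j,v_j,c_j)$ with
$$\liminf_j\big(h_{i_j}(x)+\delta_{i_j}\big)\ge h(x). \tag{4.6}$$
The right side of (4.3), evaluated at $x$, tends to $f(x)$ as $n\to\infty$. By (4.5), the levels $n_j$ are therefore bounded. Passing to a subsequence, assume they all equal $n$.

By compactness, a subnet of $(v_j,c_j)$ converges weak\* to some $(v,c)\in K_n$. The set $F=\operatorname{supp}v$ is finite, so eventually along this subnet $\operatorname{supp}v_j\supseteq F$. Only finitely many $j$ have $\operatorname{supp}v_j=F$, since $A_{n,F}$ is finite. Hence eventually $|\operatorname{supp}v_j|\ge|F|+1$, which gives
$$\delta_{i_j}w(x)+\delta_{i_j}\le\tfrac12b_{n,|F|}\,w(x).$$
Taking the limit along the subnet in (4.6) yields
$$h(x)\le v(x)-c+\rho_n(x)+\tfrac12b_{n,|F|}\,w(x).$$
This contradicts (4.4), and the claim follows.

*Conclusion.* Lemma 4.6 with $\delta=\varepsilon$ gives a convex $C^k$ function $g$ with $h\le g\le h+\varepsilon$. By (4.3), (4.5) and Lemma 4.5,
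$$f\le g\le f+9M\varepsilon(1+\|\cdot\|).$$
Since $\varepsilon$ was arbitrary, the theorem follows. ∎

**4.3.2 Proof of Theorems 4.3 and 4.4.** A $C^k$-smoothable space has an equivalent $C^k$ norm, as observed after Definition 3.1.

For the converse, first suppose $\sigma\ge\alpha\|\cdot\|$ for some $\alpha>0$. Given $\eta\in(0,1)$, Theorem 4.2 provides a convex $C^k$ function with
$$\sigma\le g\le\sigma+\eta(1+\|\cdot\|).$$
Let $\tau$ be the gauge of $\{g\le1\}$. The inclusions
$$\{\sigma+\eta\|\cdot\|\le1-\eta\}\subseteq\{g\le1\}\subseteq\{\sigma\le1\}$$
show that
$$\sigma\le\tau\le\frac{\sigma+\eta\|\cdot\|}{1-\eta}.$$
For small $\eta$, this is the required accuracy.

For $x\ne0$, the value $\tau(x)$ is the unique $t>0$ with $g(x/t)=1$. Whenever $g(z)=1$, convexity gives $g'(z)z\ge1-g(0)>0$. So $\tau$ is $C^k$ by the implicit function theorem.

For a general continuous sublinear $\sigma$, choose $\ell\in\partial\sigma(0)$. Approximate $\sigma-\ell+\frac\varepsilon2\|\cdot\|$ to accuracy $\varepsilon/2$ by the previous case, and add $\ell$ back. This proves the equivalence in Theorem 4.3. Hilbert spaces are truncatable by Section 3.1 and have $C^\infty$ norms, which gives its last statement.

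For Theorem 4.4, translate so that $0$ is interior to $C$, and let $\sigma$ be the gauge of $C$. Since $C$ is bounded, Theorem 4.3 gives a $C^k$ sublinear $\tau$ with $\sigma\le\tau\le(1+\eta)\sigma$. Take
$$S^{\rm in}=\{\tau\le1\},\qquad S^{\rm out}=(1+\eta)S^{\rm in}.$$
These bodies enclose $C$ as required, and their Hausdorff distance is at most $\eta\sup_{x\in C}\|x\|$. ∎

## 5 Applications: Convex Functions and Lipschitz Gradients

### 5.1 Beyond Sublinear Functions: Continuous Convex Functions

Our results extend to convex functions that are neither Lipschitz nor bounded. The passage from Lipschitz to continuous convex functions follows an idea of Azagra and Mudarra [1].

**Theorem 5.1.** *Let $X$ be as in Theorem 4.2, and let $\Omega\subseteq X$ be a bounded open convex set. For every continuous convex $f:\Omega\to\mathbb R$ and every $\varepsilon>0$, there is a convex $C^k$ function $g$ on $\Omega$ with $f\le g\le f+\varepsilon$.*

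*Proof.* For positive integers $m$, define the weak\*-compact sets
$$K^m=\{(q,c)\in Y^*\times\mathbb R:\|q\|\le m,\ |c|\le m,\ q-c\le f\text{ on }\Omega\}.$$
We discard the finitely many that are empty. Then $f_{K^m}\le f$ on $\Omega$. For each $x\in\Omega$, extending a subgradient at $x$ to $Y$ shows that $f_{K^m}(x)=f(x)$ for all large $m$.

Put $\delta_m=\varepsilon/(3m)$. Since $\Omega$ is bounded, Theorem 4.2 gives convex $C^k$ functions $h_m$ with
$$f_{K^m}+\delta_m\le h_m\le f_{K^m}+2\delta_m\quad\text{on }\Omega.$$
Their supremum satisfies $f<h\le f+2\varepsilon/3$, and $h_m+\delta_m\le f+\varepsilon/m$. Because $f$ is continuous, (4.2) holds with any $c_0$ strictly between $f(x_0)$ and $h(x_0)$. Lemma 4.6 with $\delta=\varepsilon/3$ finishes the proof. ∎

### 5.2 Beyond Differentiability: Preserving the Smoothness Constant

The smoothings in [19] are required to have a $\beta$-Lipschitz gradient. On any Hilbert space, this requirement is compatible with infinite differentiability, with no increase in $\beta$. Following [19], we write the function as a Moreau envelope and work with the function underneath the envelope.

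**Theorem 5.2.** *Let $\mathcal H$ be a Hilbert space, and let $f:\mathcal H\to\mathbb R$ be convex with a $\beta$-Lipschitz gradient. For all $R,\varepsilon>0$, there is a convex $C^\infty$ function $g$ with a $\beta$-Lipschitz gradient such that*
$$|g(x)-f(x)|+\|\nabla g(x)-\nabla f(x)\|\le\varepsilon\qquad\text{whenever }\|x\|\le R.$$

*Proof.* Write $\mathcal E\phi(x)=\inf_y\{\phi(y)+\frac\beta2\|x-y\|^2\}$. The convex functions with a $\beta$-Lipschitz gradient are exactly the envelopes $\mathcal E\phi$ of proper lower semicontinuous convex functions $\phi$ [2, Chapter 18]. Let $f=\mathcal E\phi$.

For $\|x\|\le R+1$, set $q_x=\nabla f(x)$ and $y_x=x-q_x/\beta$. Then
$$q_x\in\partial\phi(y_x),\qquad f(x)=\phi(y_x)+\frac{\|q_x\|^2}{2\beta}.$$
The quantities $\|q_x\|$, $\|y_x\|$ and $|\langle q_x,y_x\rangle-\phi(y_x)|$ are bounded by some $L$. Let
$$K=\{(q,c):\|q\|\le L,\ |c|\le L,\ \langle q,\cdot\rangle-c\le\phi\}.$$
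This set is weakly compact, and
$$\phi(y_x)+\langle q_x,\cdot-y_x\rangle\le f_K\le\phi.$$

Take $g_0$ from Theorem 4.2 with $k=\infty$ and accuracy $\eta$, and let $g=\mathcal Eg_0$. The envelope of the affine function above equals $f(x)$ at $x$, so $g(x)\ge f(x)$. Choosing $y=y_x$ in the infimum gives $g(x)\le f(x)+\eta'$, where $\eta'=\eta(1+L)$.

The function $g$ is convex with a $\beta$-Lipschitz gradient, and
$$\nabla g=\beta\big(I-(I+\nabla g_0/\beta)^{-1}\big).$$
The map $I+\nabla g_0/\beta$ is a $C^\infty$ bijection. Its derivative is the identity plus a positive semidefinite operator, hence invertible. So $g$ is $C^\infty$ by the inverse function theorem.

Finally, $g-f$ has a $2\beta$-Lipschitz gradient and takes values in $[0,\eta']$ on the ball of radius $R+1$. For $\|x\|\le R$ and $0<t\le1$, a step of length $t$ along its gradient gives
$$t\,\|\nabla g(x)-\nabla f(x)\|\le\eta'+\beta t^2 .$$
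Take $t=\sqrt{\eta'}$ and let $\eta$ be small. ∎

The same conclusion, without convexity of $g$, holds for any $f$ with a $\beta$-Lipschitz gradient. Apply Theorem 5.2 to $f+\frac\beta2\|\cdot\|^2$ with constant $2\beta$, and subtract the quadratic.
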